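# Ergodicity and Absence of Ballistic Transport in Generic Smooth Chains of Rotators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an infinite Hamiltonian chain of rotators with a smooth, translation invariant, rapidly decaying potential. There is no noise, friction or disorder. At any given temperature we prove that, for a Baire generic potential in the $C^\infty$ topology, the Gibbs state is weakly mixing in time and the energy is the only extensive conserved quantity. In particular, energy transport is not ballistic. The proof uses the decoupling of fast rotators, usually an obstacle to relaxation, to produce relaxation.

## 1. Introduction

Does a long Hamiltonian chain forget everything about its initial state except its energy? The theory of heat conduction assumes that it does [BLR, Sp].

For chains of rotators, rigorous work has mostly measured how slow this forgetting can be. Cuneo, Eckmann and Wayne [CEW] showed that a fast rotator decouples from its neighbors. They bounded from below the very small rate at which a distant damping removes its energy, and they questioned the relevance of stationary states for very large chains. A strict Lyapunov function for their model was found in [DLS]. De Roeck and Huveneers [DH] proved that transport at high temperature is slow to all orders of perturbation theory. Steady states for short chains between heat baths were constructed in [CEP, CE].

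In the other direction, harmonic crystals [LL] and hard rods [AGL] are ergodic in infinite volume, but they have infinitely many extensive conserved quantities. Such quantities can be destroyed by adding noise [FFL, OVY]. Deterministic results build chaos into the model, either in each cell of a finite system in a weak coupling limit [DL], or through an external force [CLO]. The general theory reduces the Euler scale to a Hilbert space of conserved quantities [Sp, Do], without identifying this space.

We identify it for generic chains of ordinary rotators: it is one-dimensional. Each site has a single, integrable degree of freedom. The temperature is arbitrary, and only the potential is perturbed, by an amount that is small with all its derivatives.

Several ingredients are borrowed. The category argument goes back to Oxtoby and Ulam [OU], and the normal form is that of [CEW]. A random potential acts as a noise as long as the trajectory avoids its past, as in Kesten and Papanicolaou [KP]. Random kicks combined with shear give exponential growth, as for the random oscillator [APW]. We also use forward and backward martingales [LZ], and the last step is a linear version of the argument of [FFL]. The new point is a proof that an infinite chain, close to an arbitrary given one, does avoid its past.

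## 2. Model and statement of results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. An *interaction* is a sequence $\Phi=(\Phi_n)_{n\ge1}$ with $\Phi_n\in C^\infty(\mathbb T^n)$ and
$$\|\Phi\|_r=\sum_n n^r\|\Phi_n\|_{C^r}<\infty\quad\text{for all } r .$$
Here $\|\cdot\|_{C^r}$ is the largest supremum of a partial derivative of order at most $r$. The interactions form a Fréchet space $\mathcal B$, in which trigonometric polynomials of finite range are dense. The Hamiltonian is
$$H=\sum_x \tfrac12 I_x^2+V(\phi),\qquad V=\sum_x\sum_n\Phi_n(\phi_x,\dots,\phi_{x+n-1}).$$

The forces are bounded and Lipschitz, so the flow exists on $\mathbb Z$ for all initial data. We write $U_tf$ for the evolution of an observable, $f^x$ for its translate, and $\bar f_T=\frac1T\int_0^TU_tf\,dt$. Let $\mu$ be the Gibbs state at inverse temperature $\beta$. It is the limit of the Gibbs measures on the rings $\mathbb Z_N$, and it is invariant.

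A function is *local* if it is continuous, depends on finitely many sites, and grows at most polynomially. The space $\mathcal H$ of extensive observables is the completion of the local functions for
$$\langle\!\langle f,g\rangle\!\rangle=\sum_x \mathrm{Cov}_\mu(f,g^x),$$
modulo vectors of norm zero. The group $U_t$ is unitary on $\mathcal H$. The energy density and the energy current are
$$e=\tfrac12I_0^2+\sum_n\Phi_n(\phi_0,\dots,\phi_{n-1}),\qquad j=-\sum_n\sum_{0\le i<n} i\,I_i\,\partial_{\phi_i}\Phi_n(\phi_0,\dots,\phi_{n-1}).$$

**Theorem 2.1.** *Fix $\beta>0$. There is a dense $G_\delta$ subset of $\mathcal B$ on which the following hold.*

*(i) The flow is ergodic and weakly mixing with respect to $\mu$.*

*(ii) Every $U_t$-invariant vector in $\mathcal H$ is a multiple of $e$.*

*(iii) The Drude weight vanishes: $\lim_{T\to\infty}\langle\!\langle \bar j_T,\bar j_T\rangle\!\rangle=0$.*

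**Remark 2.2.** By (ii) and von Neumann's theorem, $\bar f_T$ converges in $\mathcal H$ to the projection of $f$ on $e$. This is the Boltzmann–Gibbs principle. Countably many temperatures can be treated at once.

**Remark 2.3.** Every undamped chain of [CEW] is a limit of interactions covered by the theorem. The theorem does not decide the case of a prescribed interaction. It gives no rate, so it does not show that the conductivity is finite, and it does not classify stationary states far from equilibrium.

### 2.1 The relation to KAM

With finitely many degrees of freedom, KAM tori prevent generic smooth Hamiltonians from being ergodic [MM]. There is no conflict with Theorem 2.1. The volume is infinite from the start, and our perturbations couple more and more rotators as they become smaller.

## 3. Phenomenology

This section is only a guide to the proof.

We add a tiny potential whose coefficients are chosen at random, once and for all. Which coefficient acts at a site is determined by the angles in a long window, which we call the *address*. If no address is visited twice, the coefficients act as fresh noise and destroy all conservation laws except energy (Sect. 7).

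The difficulty is that the given chain might be very recurrent. Moreover, a smooth potential moves the state by much less than the resolution at which it reads the address. We therefore need an amplifier.

Every long window contains blocks of fast, non-resonant rotators. The interior of such a block is almost integrable, so it moves along a known track. A small potential placed along this track amplifies differences exponentially, whatever the slow neighbors do (Sect. 5). Fresh coefficients then produce fresh addresses, and the process sustains itself (Sect. 6).

## 4. Notation and tools

By scaling we take $\beta=1$. Given the angles, the $I_x$ are then independent standard Gaussians. Put $|f|_*=\sup_\phi E(f^2|\phi)^{1/2}$. In the next two lemmas, the constants depend on $\Phi$ only through a bound on $\|\Phi\|_{20}$, and the statements hold on $\mathbb Z$ and on rings.

**Lemma 4.1.** *Let $\delta(k)=Ck^{-8}$, or $\delta(k)=Ce^{-ck/d}$ if $\Phi$ has range at most $2d$. If $f$ and $g$ depend on intervals at distance $k$, then $|\mathrm{Cov}(f,g)|\le\delta(k)|f|_*|g|_*$. Changing the volume or the boundary condition at distance $k$ changes $Ef$ by at most $\delta(k)|f|_*$.*

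The proof is in Appendix A. In particular, if $f$ depends on $n$ consecutive sites, then
$$\mathrm{Var}\sum_x c_xf^x\le Cn\,|f|_*^2\sum_x c_x^2. \tag{4.1}$$

**Lemma 4.2.** *Let $f$ be local, bounded and Lipschitz. Let $U_t^n$ be the evolution under the terms of $H$ inside $[-n,n]$. Then $\sup|U_tf-U^n_tf|\le C_fe^{C|t|}n^{-8}$. For range at most $2d$, one can replace $n^{-8}$ by $2^{-n/2d}$.*

*Proof.* Apply Gronwall's inequality with the weights $(1+|x|)^{-8}$ or $2^{-|x|/2d}$. ∎

Let $[f]^2=\mathrm{Var}_\mu f+\langle\!\langle f,f\rangle\!\rangle$. By the two lemmas, $[\bar f_T]$ is continuous in $\Phi$ for such $f$. We call $f$ *null* if $\inf_T[\bar f_T]=0$. By von Neumann's theorem this means $[\bar f_T]\to0$. Null functions form a closed, translation invariant subspace, which contains constants and time derivatives.

**Definition 4.3.** A function is *elementary* if it has the form $f=\partial_{I_0}Y_0+\partial_{I_1}Y_1$, where $Y$ is a smooth, compactly supported function of finitely many sites and $I_0Y_0+I_1Y_1=0$. We also require that, on the support of $Y$, the pair $(\phi_0,\phi_1)$ lies in a product of proper arcs and one of $I_0,I_1$ has a fixed nonzero sign.

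The core of the paper is the following statement.

**Proposition 4.4.** *Let $f$ be elementary, let $\Phi^0$ be a trigonometric polynomial of finite range, and let $r\ge20$, $\varepsilon>0$. There are $\Phi\in\mathcal B$ and $T$ such that $\|\Phi-\Phi^0\|_r<\varepsilon$ and $[\bar f_T]<\varepsilon$ for $\Phi$.*

Sections 5–7 prove it. We fix $f$, $r$ and $\Phi^0$, with range at most $R$ and Hamiltonian $H^0$. The large parameter is an integer $L$, and constants do not depend on $L$.

## 5. A block of fast rotators

Set
$$K=L^{40},\quad h=L^{-2/3},\quad \eta=K^{-A},\quad \tau=\frac{L^4}{K\eta},\quad t_1=L^{12}\tau,$$
with $\tau$ rounded to a multiple of $2h$. Here $A=A(r)$ is large, and exponents written $K^C$ do not depend on $A$. Fix $\nu\ge100$ such that $L^\nu\ge t_1^{20}$. We use four nested sets of sites:

- the set $\mathsf F=\{1,2,4,\dots,2^\nu\}$, which meets each of its other translates in at most one site;
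- the *core* $\mathsf C$, made of the sites within distance $(\nu+1)R$ of $[1,2^\nu]$;
- the *block* $\mathsf B$, made of the sites within distance $100R$ of $\mathsf C$;
- the *box* $[-t_1^4,t_1^4]$.

Choose $\omega\in[1,2]^{\mathsf B}$ with rationally independent components and with $\mathrm{dist}(u\omega_{\mathsf F},2\pi\mathbb Z^{\mathsf F})\ge cu^{-2/\nu}$ for $u\ge1$. Almost every $\omega$ qualifies.

### 5.1 Eliminating non-resonant interactions

Consider the domain where $|I_z-L\omega_z|\le1$ on $\mathsf B$ and $|I_z|\le3\sqrt L$ elsewhere. In the next lemma, the bounds $O(\cdot)$ persist under $\phi$-derivatives and gain a factor $1/L$ under each $I$-derivative.

**Lemma 5.1.** *For $z\in\mathsf B$ there is a local function $J_z=I_z+O(L^{-1})$ with $\{J_z,H^0\}=O(L^{-\nu})$. For $z\in\mathsf F$ there is also $\tilde\phi_z=\phi_z+O(L^{-2})$ with $\{\tilde\phi_z,H^0\}=J_z+O(L^{-\nu})$. For $z\in\mathsf F$, these functions and the remainders depend only on the core.*

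*Proof.* As in [CEW], remove the Fourier modes involving an angle of $\mathsf B$ by a formal Lie series in powers of the potential. At each order only finitely many denominators $m\cdot I$ occur. They have $m|_{\mathsf B}\ne0$, so they exceed $cL$ in modulus.

Each term of order $i$ lives on at most $iR$ consecutive sites. It is homogeneous in $I$, of degree $2-2i$ in the Hamiltonian and $1-2i$ in the generator. Up to order $\nu$, the new actions in $\mathsf B$ are conserved. Up to the same order, the terms containing a site of $\mathsf F$ lie inside $\mathsf B$ and so contain no angles. Hence the new frequencies in $\mathsf F$ are conserved too.

Let $J_z$ be the new frequency for $z\in\mathsf F$ and the new action otherwise, and let $\tilde\phi_z$ be the new angle. Express them in the old variables and truncate at order $\nu$. Homogeneity gives the bounds. ∎

### 5.2 The track and the pulses

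Let $\Omega=L\omega_{\mathsf F}$. The *track* is the curve $\{\Omega s:-10\le s\le t_1+20\}$ in $\mathbb T^{\mathsf F}$. Its different windings are at distance at least $L^{-1/5}$. Near it we write $\phi_{\mathsf F}=\Omega s+\vartheta$, with $\vartheta\in\Omega^\perp\simeq\mathbb R^\nu$. We split $I_{\mathsf F}$ and $J_{\mathsf F}$ accordingly into $\parallel$ and $\perp$ parts. The *tube* is the set $|\vartheta|\le1/L$. A site $y$ is *marked* if $\phi_{y+\mathsf F}$ lies in the tube.

Fix a smooth $B\ge0$, supported in $[-1,1]$, with $\sum_lB(\cdot-l)=1$. Fix a cutoff $\chi$, supported in the unit ball and equal to 1 on the ball of radius $1/2$. Put $\lambda_z=KL^{-\mathrm{dist}(z,\mathsf C)/2R}$ and $\kappa_z=\lceil\lambda_z\rceil$, and define
$$P=L^2\chi(L\vartheta)\sum_{i=1}^{t_1/h}\eta_{\lceil i/2\rceil}B\big(KL^2(s-ih)\big)\sum_{m,z}\frac{\lambda_z}{\kappa_z}\,\mathrm{Re}\big(g_{imz}e^{\mathrm i\psi_{mz}}\big),\qquad \psi_{mz}=Km\cdot\vartheta+\kappa_z\phi_z .$$
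Here $m\in\{\pm1\}^\nu$, the site $z$ runs over the box without $\mathsf F$, and the $g_{imz}$ are complex numbers.

The $i$-th term is a *pulse*. The $k$-th *step* is the $s$-interval $[(2k-\frac32)h,(2k+\frac12)h]$, which contains two pulses. One step in every $\tau/2h$ is *strong*, with $\eta_k=\eta$. The others have $\eta_k=\eta/t_1^2$. Thus $\sum\eta_k\le2L^{12}\eta$ and $\eta_k^2\ge L^{1-\nu}$.

If $|g|\le L$, then $\|P\|_r\le C\eta K^{2r}\to0$. The absolute value of the force then integrates to at most $CL^2\eta_k$ over a step.

Let $\mathcal E_c(s_0)$ be the set of states of the box with
$$|s-s_0|\le c,\quad |\vartheta|\le\frac c{10L},\quad |J_z-L\omega_z|\le\frac{c}{L^3t_1}\ \ (z\in\mathsf B),\quad |I_z|\le c\sqrt L\ \ (z\notin\mathsf B).$$
Let $\mu^0$ be the Gibbs measure of $H^0$ restricted to the box. On these sets the Gibbs weight of the block varies only by a bounded factor, and $I_{\mathsf B}\mapsto J_{\mathsf B}$ is close to the identity. So the measures $\mu^0(\mathcal E_c(s_0))$, for $c=1,2$, are comparable to each other and at least $e^{-C_1L^2}$. Set
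$$d=\lceil e^{4C_1L^2}\rceil,\qquad \theta=d^{-20},\qquad a=d^{-40r},\qquad b=\chi(L\vartheta)B(s/\theta)\,\vartheta_1 .$$
The *local model with seed* $u\in\{0,1\}$ is the Hamiltonian $H^0+P+uab$ on the box.

### 5.3 Long-time stability

Consider a local trajectory starting in $\mathcal E_1(s_0)$, with $-2\le s_0\le t_1+5$. We call it *clean* if the following hold for $0\le t\le t_1+15-s_0$. It lies in $\mathcal E_2(s_0+t)$, and no other translate of $\mathsf F$ in the box comes within $1/L$ of the tube.

**Lemma 5.2.** *The proportion of initial conditions in $\mathcal E_1(s_0)$ with a clean trajectory tends to 1, uniformly in $s_0$, $u$ and $|g|\le L$.*

*Proof.* As long as the actions outside $\mathsf B$ are below $2\sqrt L$, Lemma 5.1 applies. The $J_z$ then change by at most $CL^{14}\eta+CL^{-\nu}t_1=o(L^{-3}/t_1)$. Hence $\phi_{\mathsf F}(t)=\phi_{\mathsf F}(0)+\Omega t+O(L^{-2})$, and the trajectory stays in $\mathcal E_2(s_0+t)$.

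Sample the time with mesh $L^{-3}$. At the last sample before a failure, the state is in $\mathcal E_2$. At that time either an outside action exceeds $\frac32\sqrt L$, or another translate of $\mathsf F$ is within $2/L$ of the tube.

The first event has relative measure at most $Ct_1^4e^{-L}$. For the second, a translate has at least $\nu$ angles outside $\mathsf F$. The projection of the enlarged tube on these angles has volume at most $CLt_1L^{1-\nu}$. So the second event has relative measure at most $Ct_1^4\cdot t_1^{-18}$.

The invariant Gibbs measure of the local model is comparable to $\mu^0$. Summing over the $CL^3t_1$ samples completes the proof. ∎

### 5.4 Amplification

**Proposition 5.3.** *There are $g$ with $|g|\le L$, a time $t_*\in[20,t_1+5]$, and a set $\mathcal A\subset\mathcal E_1(-2)$ with $\mu^0(\mathcal A)\ge d^{-1/3}$, with the following property. For initial conditions in $\mathcal A$, the trajectories with seeds 0 and 1 are both clean. At time $t_*$ their block angles differ by at least $\frac12L^{-100}$.*

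*Proof.* Let the real and imaginary parts of the $g_{imz}$ be independent standard Gaussians, and fix an initial condition in $\mathcal E_1(-2)$. Consider the event that $|g|\le L$, both trajectories are clean, and their block angles never differ by more than $L^{-100}$ before time $t_1+4$. We show that its probability is $o(1)$, uniformly in the initial condition.

*Step 1: variables.* We use $s$ as time, noting that $\dot s=I_\parallel/|\Omega|=1+O(L^{-2})$. We write $\delta$ for the difference of the two trajectories at equal $s$. Let $\Delta_k$ be the value at the start of step $k$ of
$$\Delta=\Big(\sum_z\lambda_z^2\,(\delta\phi_z^2+h^2\delta I_z^2)\Big)^{1/2}.$$

Accelerations are bounded. So on our event the block actions differ by at most $CL^{-50}$. Since $\lambda_z\le L^{-10}$ outside $\mathsf B$, it follows that $\Delta\le1/L$. We stop the construction below as soon as this bound, cleanliness or $|g|\le L$ fails.

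Let $(\tilde s,\tilde\vartheta)$ be the coordinates of $\tilde\phi_{\mathsf F}$, and put
$$v=|\Omega|J_\perp/J_\parallel,\qquad \hat\vartheta=\tilde\vartheta-v(\tilde s-s).$$
These are functions of the core. We have $\partial_Iv=\partial_II_\perp+O(L^{-2})$ and $|\delta\hat\vartheta|\le C\Delta/K$. Under $H^0$,
$$dv/ds=O(L^{-\nu}),\qquad d\hat\vartheta/ds=v+O(L^{-\nu}).$$

Write $x=\delta v$, and let $x_k$ be its value after step $k$. To first order, the seed changes $v$ by $a\int\{v,b\}dt$, and likewise for $J_\parallel$. Integrating the term with $B'$ by parts gives
$$|x_0|=a\theta(1+o(1)),\qquad |\delta J_\parallel|\le Ca\theta .$$

*Step 2: one step.* Continue both trajectories through step $k$ without its pulses. Summing over the centers of the two pulses, define
$$\Gamma_k^2=\sum_{\text{pulses}}\sum_{z\notin\mathsf F}\frac{\lambda_z^2}{\kappa_z^2}\big(K^2|\delta\vartheta|^2+\kappa_z^2\delta\phi_z^2\big).$$
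We claim that
$$c\,\Gamma_k\le\Delta_k\le C(\Gamma_k+K|\delta J_\parallel|). \tag{5.1}$$

The equations are $d\phi_z/ds=I_z/\dot s$ and $dI_z/ds=-\partial_zV/\dot s$. The difference of the factors $1/\dot s$ contributes $O(|\delta I_\parallel|)$, and $K|\delta I_\parallel|\le K|\delta J_\parallel|+C\Delta/L$. Weights at distance $R$ differ by a factor at most $L^{1/2}$, and $h^2L^{1/2}\to0$. So between the pulses $\delta\phi$ changes by $h\,\delta I$, up to a weighted error $o(\Delta_k)+CK|\delta J_\parallel|$. There is no ambiguity modulo $2\pi$, because $h|\delta I_z|\to0$. This proves (5.1).

To first order, pulse $i$ changes $v$ by
$$\int\{v,P\}\,dt=-\eta_k\sum_{m,z}\frac{\lambda_z}{\kappa_z}\,\mathrm{Re}\Big(g_{imz}\int\Xi_{mz}\,e^{\mathrm i\psi_{mz}}\,ds\Big).$$
The kernel $\Xi_{mz}$ depends only on the core. In $L^1(ds)$ it is within $O(1/L)$ of $\mathrm im\,KL^2B(KL^2(s-ih))$, and its Lipschitz constant is at most $L^3$. During a pulse, $\psi_{mz}$ varies by $O(1/L)$, and the weighted variation of $\delta\psi_{mz}$ is at most $\Delta_k/K$.

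Therefore the first-order change $G_k$ of $x$ during the step is a centered Gaussian vector, given the past. Up to a Gaussian term of variance $C\eta_k^2\Delta_k^2/L^2$, it has covariance
$$\eta_k^2\sum_{\text{pulses}}\sum_{m,z}\frac{\lambda_z^2}{\kappa_z^2}\,|e^{\mathrm i\delta\psi_{mz}}-1|^2\,mm^{T}.$$

Since $\Delta\le1/L$, we have $|\delta\psi_{mz}|\le\pi+o(1)$. So $|e^{\mathrm i\delta\psi}-1|$ lies between $\frac12|\delta\psi|$ and $|\delta\psi|$. For a unit vector $n$, the average over $m$ of $(m\cdot n)^2(m\cdot y+y')^2$ is at most $3(|y|^2+y'^2)$. Hence this matrix has trace comparable to $\eta_k^2\Gamma_k^2$, and its trace is at least $\nu/12$ times its norm.

Call the step *active* if $\Gamma_k\ge K|\delta J_\parallel|$. By (5.1), the covariance $\mathcal C_k$ of $G_k$ in an active step satisfies
$$\mathrm{tr}\,\mathcal C_k\ge6\|\mathcal C_k\|,\qquad \mathrm{tr}\,\mathcal C_k\asymp\eta_k^2\Delta_k^2 . \tag{5.2}$$
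In an inactive step, $\Delta_k\le CK|\delta J_\parallel|$.

Taylor's formula in $\eta_k$, Gronwall's inequality in the weighted norm, and the bound $L^{1-\nu}\le\eta_k^2$ give
$$|x_k-x_{k-1}-G_k|\le K^C\eta_k^2\Delta_k. \tag{5.3}$$
In the same way, $x$, $\delta J_\parallel$ and $\delta\hat\vartheta-\int x\,ds$ vary by at most $L^3\eta_k\Delta_k$ during the step.

*Step 3: a martingale.* Summing over the active steps $i\le k$ only, put
$$X_k=x_0+\sum G_i,\qquad S_k^2=|x_0|^2+\sum\mathrm{tr}\,\mathcal C_i .$$
Summing over all steps $i\le k$, the bounds of Step 2 give
$$\sum\eta_i\Delta_i\le C\sqrt{t_1/h}\,S_k+CK\Big(\sum\eta_i\Big)\max|\delta J_\parallel|,\qquad \max|\delta J_\parallel|\le CS_0+L^3\sum\eta_i\Delta_i .$$
Since $KL^3\sum\eta_i\to0$, we get $\sum\eta_i\Delta_i\le L\sqrt{t_1}\,S_k$. The inactive steps contribute at most $K^C\sqrt\eta\,S_k$ to this sum. With (5.2) and (5.3), this yields
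$$\eta_k\Delta_k\le CS_k,\qquad |x_k-X_k|\le L^{-4}S_k . \tag{5.4}$$
Moreover $S_k\le1$, because $\Delta\le1/L$.

Interpolate $X$ by Brownian motions with covariances $\mathcal C_k$, and let $S^2$ increase linearly in each step. For $\varrho\ge S_0$, Itô's formula and (5.2) show that
$$\big(|X|^2+\tfrac12(\varrho^2-S^2)_+\big)^{-1/2}$$
is a supermartingale. Its initial value is at most $\sqrt2/\varrho$. So the probability that $|X|\le L^{-3}S$ at some time when $S\in[\varrho,2\varrho]$ is at most $CL^{-3}$. Only $CL^2$ dyadic values of $\varrho$ lie between $S_0$ and 1. Thus, with probability $1-o(1)$,
$$|X_k|\ge L^{-3}S_k\quad\text{for all }k. \tag{5.5}$$

*Step 4: growth.* A *round* runs from one strong step to the next, both included. Suppose $S^2$ grows by a factor less than $1+L^{-9}$ in some round. By the exponential martingale inequality, $X$ then varies by at most $L^{-3}S/10$ in that round, outside an event of probability $e^{-cL^3}$.

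By (5.4) and (5.5), $\delta\hat\vartheta$ changes during the round by at least
$$\tfrac12\tau L^{-3}S-CL^4\sqrt{t_1}\,S\ge\tfrac13\tau L^{-3}S .$$
Since $|\delta\hat\vartheta|\le C\Delta/K$, one of the two strong steps has $\eta\Delta_k\ge c\,\eta K\tau L^{-3}S\ge cLS$. This contradicts (5.4).

So, with probability $1-o(1)$, all $L^{12}-1$ rounds increase $S^2$ by that factor. Then $S^2\ge S_0^2e^{cL^3}>1$, which is impossible. This proves the claim made at the start.

*Step 5: conclusion.* By Lemma 5.2 and Fubini's theorem, there is a $g$ for which half of $\mathcal E_1(-2)$ gives two clean trajectories that separate by $L^{-100}$. Half of this separation persists for a time $cL^{-100}$. A second use of Fubini's theorem gives $t_*$ and $\mathcal A$. Finally $t_*\ge20$, since differences grow at most like $ae^{Ct}$. ∎

From now on $g$ and $t_*$ are fixed.

## 6. The chain avoids its past

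### 6.1 The random potential

Let $\chi_*$ be a smooth cutoff in the tube, with gradient $O(L)$. We take it supported in $|s-t_*|\le6$ and equal to 1 for $|s-t_*|\le5$, $|\vartheta|\le1/2L$. The *address* at $x$ is
$$Z_x=(\zeta^x,\dots,\zeta^{x+d-1}),\qquad \zeta=\chi_*\cdot\big(1,(\cos\phi_z,\sin\phi_z)_{z\in\mathsf B}\big).$$

Let $d'-1$ be the number of coordinates of $Z_x$. Take $d'$ cubic grids of mesh $1/d$, shifted along the diagonal by multiples of $1/dd'$. For every point there is one grid whose faces are all at distance at least $1/2dd'$.

For each cube $\sigma$, let $\pi_\sigma$ be a product cutoff. It equals 1 at distance at least $1/2dd'$ inside $\sigma$, and it vanishes within $1/4dd'$ of the faces. Put $\Pi_\sigma=\pi_\sigma/(\sum\pi_{\sigma'}^2)^{1/2}$. At every point some $\pi_\sigma$ equals 1, at most $d'$ of them are nonzero, and $\sum\Pi_\sigma^2=1$. Each $\phi$-derivative of $\pi_\sigma(Z_0)$ or $\Pi_\sigma(Z_0)$ costs at most a factor $d^4$.

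Let $Q=(Q_1,Q_2)$ be the real coordinates $\phi_0,\phi_1$, ordered and signed so that $\dot Q_1\ge c>0$ on the support of the field $Y$ of Definition 4.3. Put $Q_0=1$, and let $\chi_0(Q)$ be a cutoff equal to 1 near that support. For $\iota=(\sigma,l,i)$, with $l\in\mathbb Z$ and $i\in\{0,1,2\}$, define
$$w_\iota=\Pi_\sigma(Z_0)\,\chi_0(Q)\,B(Q_1/\theta-l)\,Q_i .$$
Let $\mathsf q$ be smooth and 1-periodic, equal to 0 on $[0,0.4]$ and to 1 on $[0.5,0.9]$. We add to $\Phi^0$ all translates of
$$W=P+a\,\mathsf q\Big(\sum_\sigma\alpha_\sigma\pi_\sigma(Z_0)\Big)\,b+a'\sum_\iota\gamma_\iota w_\iota,\qquad a'=e^{-t_1^2}.$$

The finitely many coefficients are independent. The $\alpha_\sigma$ are uniform on $[0,1]$, and the $\gamma_\iota$ have density $\rho(u)\propto(1-u^2)^5$ on $[-1,1]$. The range of $W$ is at most $2d$, and $\|W\|_r\to0$ uniformly in the coefficients.

We work on the ring $\mathbb Z_N$ during the time interval $[-1,T+1]$, with $T=\lceil a'^{-3}\rceil$ and $N=T^2$. Note that $\log N$ is bounded by a power of $\log d$. Let $\mathbb M$ be the probability measure on coefficients and states proportional to $e^{-H}$ times the law of the coefficients. It is invariant under the flow. Given the coefficients, it is the Gibbs measure.

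We say that $\alpha_\sigma$ is *touched* when some translate of the configuration lies in the supports of both $\pi_\sigma(Z_0)$ and $b$. Likewise $\gamma_\iota$ is touched when some translate lies in the supports of the three cutoffs in $w_\iota$. Let $\mathcal F_t$ be generated by the state at time $-1$ and the coefficients touched up to time $t$.

Changing an untouched coefficient changes neither the past trajectory nor its weight. Hence, *given $\mathcal F_t$, the untouched coefficients are independent and have their original laws.*

### 6.2 Comparison with the local model

**Lemma 6.1.** *Suppose the box starts in $\mathcal E_1(s_0)$, and the local trajectory with seed $u$ is clean. Suppose also that either $s_0\ge2$, or the factor $\mathsf q$ is locally constant and equal to $u$ while the support of $b$ is crossed. Then the true and local block angles agree within $d^{-2}$ until $s=t_*+5$.*

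*Proof.* Suppose the two states agree within $L^{-3}$ on $|z|\le n$. Forces are bounded, so during the next time interval of length $L^{-2}$ no site $y\ne0$ with $|y|\le n-C$ becomes marked.

The first two terms of $W$ act only near marked sites, up to exponential tails. So on $|z|\le n-t_1^2/2$ the equations differ by at most $e^{-t_1^{3/2}}$. The only exception is a force of size at most $ad^6$ on the block, when $\chi_*\neq 0$. This lasts for a time less than 12.

Apply Gronwall's inequality with exponential weights, giving up $t_1^2$ sites in each interval. There are fewer than $2L^2t_1$ intervals, so the box is large enough. The total error is at most $e^{-t_1}+Cad^6$. ∎

**Lemma 6.2.** *Let $\mathcal A'$ be a set of clean initial conditions. Given the coefficients and the sites outside the box, $\mathcal A'$ has probability at least $c\,\mu^0(\mathcal A')$.*

*Proof.* The two energies of the box differ by at most $C(1+n)$, where $n$ is the number of marked sites $y$ with $y+\mathsf F$ in the box. On $\mathcal A'$ we have $n=1$. To compare the normalizations, split the sites $y$ into boundedly many classes with disjoint translates of $\mathsf F$. Each site is marked with conditional $\mu^0$-probability at most $t_1^{-18}$. Hölder's inequality then gives $E_{\mu^0}e^{Cn}\le2$. ∎

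### 6.3 Non-recurrence

A *collision* is a pair $(x,t)$, $(x',t')$ such that
$$|Z_x(t)-Z_{x'}(t')|_\infty\le3/d,\qquad\text{with } x\ne x'\text{ or }|t-t'|\ge L^{-2}.$$
Let $\mathcal G$ be the event that, during $[-1,T+1]$, all actions are at most $d$ in modulus and there is no collision.

**Proposition 6.3.** $\mathbb M(\mathcal G^c)\le e^{-d^{1/3}}$.

*Proof.* The bound on the actions fails with probability at most $e^{-d}$, and we assume that it holds. Addresses then move at speed at most $d^2$. We discretize the times with mesh $d^{-4}$. It suffices to treat fixed $x,x'$ and $t'\le t$, with $3/d$ replaced by $6/d$, and to obtain a bound $e^{-c\sqrt d}$.

*Lags $t-t'\le t_*$.* Put $s_0=\max(t_*-(t-t'),2)$. Consider the indices $0\le i<d$ for which the box at $x+i$, at time $t'$, is a clean initial condition in $\mathcal E_1(s_0)$. If $x'\ne x$, require also that $x'+i$ be unmarked at time $t'$.

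When $x'+i+\mathsf F$ lies in the box, this last condition is part of cleanliness. Otherwise it can be ensured by one angle outside the box, with conditional probability at least $c$.

There are $d/L^C$ indices that involve disjoint sets of sites. By Lemmas 5.2 and 6.2, each succeeds with conditional probability at least $d^{-1/3}$. So at least one succeeds, except with probability $e^{-\sqrt d}$.

For such an index, Lemma 6.1 shows that $\chi_*=1$ at site $x+i$ and time $t$. If $x'\ne x$, then $\zeta^{x'+i}(t')=0$. If $x'=x$, the block has moved by at least $c/L$ along the track. In both cases there is no collision.

*Lags $t-t'>t_*$.* Consider the first collision. Put $t_0=t-t_*$, so that $t'\le t_0$ and no collision occurs up to time $t_0+4$. The target $Z_{x'}(t')$ is $\mathcal F_{t_0}$-measurable.

By Lemma 6.2, except with probability $e^{-\sqrt d}$, there are at least $\sqrt d$ sites $y\in[x,x+d)$ whose boxes are disjoint and lie in $\mathcal A$ at time $t_0$. By Proposition 5.3 and Lemma 6.1, each such $y$ has a seed $u_y$ which makes $\zeta^y(t)$ miss the target by more than $6/d$. This seed is $\mathcal F_{t_0}$-measurable.

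The block at $y$ reaches the support of $b$ before time $t_0+4$. At that moment, choose a cube $\sigma$ with $\pi_\sigma(Z_y)=1$. The coefficient $\alpha_\sigma$ has not been touched before. Indeed, the block was outside the support of $b$ during the preceding time $L^{-2}$, and any other touch would be a collision.

Given the past and the other coefficients, the argument of $\mathsf q$ is therefore uniform modulo 1. It varies by $O(d^{-14})$ during the crossing. So, with conditional probability at least $1/4$, its value at entry guarantees that $\mathsf q=u_y$ throughout the crossing.

Treat the sites $y$ in the order of their entry times. They use different cubes, again because there is no collision. The probability that none of them receives its seed $u_y$ is at most $(3/4)^{\sqrt d}$. ∎

## 7. Estimating the time averages

We now prove Proposition 4.4. Write $Y_1,Y_2$ for the components of $Y$ in the coordinates $Q$, and redefine $Y_0=-Y_1Q_1-Y_2Q_2$. For $\iota=(\sigma,l,i)$ put
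$$\psi_\iota=\Pi_\sigma(Z_0)\,\theta^{-1}\dot Q_1\,B(Q_1/\theta-l)\,Y_i .$$
Let $t_2=C\theta$, with $C$ so large that $Q_1$ advances by more than $4\theta$ in time $t_2$ near the support of $Y$.

Over a time $t_2$, Picard iteration gains a factor $C\theta$ for every $2d$ sites. So changes made at distance more than $d^2$ affect the flow, and its first derivatives, by at most $2^{-d}$. Both $2^{-d}$ and $\mathbb M(\mathcal G^c)$ are smaller than any power of $1/N$. All terms below are bounded in $L^4(\mathbb M)$ by a power of $N$, so errors of these two kinds are negligible.

### 7.1 An exact identity

Define
$$m_\iota^\pm=\rho(\gamma_\iota)^{-1}\,\partial_{\gamma_\iota}\big[\rho(\gamma_\iota)\,U_{\pm t_2}\psi_\iota\big],$$
where the derivative is taken at a fixed state. In the difference below, the terms containing $\rho'$ cancel. Duhamel's formula gives
$$U_{-t_2}m_\iota^+-U_{t_2}m^-_\iota=a'\int_{-t_2}^{t_2}U_{-s}\Big\{U_s\psi_\iota,\sum_xw_\iota^x\Big\}\,ds. \tag{7.1}$$
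On $\mathcal G$ only $x=0$ contributes, since any other term would require a collision. Put
$$\mathsf b_s=\sum_\iota\{U_s\psi_\iota,w_\iota\},\qquad \mathbf w=\sum_\iota\nabla_\phi w_\iota\int_{-t_2}^{t_2}U_s\psi_\iota\,ds .$$
Then $\int_{-t_2}^{t_2}\mathsf b_s\,ds=-\mathrm{div}_I\mathbf w$.

**Lemma 7.1.** *If the actions within distance $d^2$ are at most $d$ in modulus, then $|\mathrm{div}_I\mathbf w-f|\le\theta d^{10}$.*

*Proof.* Use primes for the state at time $s$, held fixed when taking the gradient. Then
$$\mathbf w=\int_{-t_2}^{t_2}\frac{\dot Q_1'}\theta\,\nabla_\phi\big[\mathcal P\,\mathcal Q\;Y'\!\cdot(Q-Q')\big]\,ds,$$
where
$$\mathcal P=\sum_\sigma\Pi_\sigma(Z_0)\Pi_\sigma(Z_0'),\qquad \mathcal Q=\sum_lB(Q_1/\theta-l)B(Q_1'/\theta-l).$$

We have $\int\theta^{-1}\dot Q_1'\,\mathcal Q\,ds=1$. So the term in which the gradient falls on $Q-Q'$ equals $Y$ exactly, once $\mathcal PY'$ is replaced by $Y$. The replacement error $\mathcal PY'-Y$ is $O(\theta d^8)$, together with its first $I$-derivatives.

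Since $Y\cdot\dot Q=0$, the factor $Y'\cdot(Q-Q')$ is $O(\theta^2)$ in the same sense. It multiplies $\nabla_\phi(\mathcal P\mathcal Q)=O(1/\theta)$. Summing over the at most $2d$ components gives the bound. ∎

### 7.2 The martingale terms

Let $\sum c_x^2=1$ and $F=\sum c_xf^x$. Sum the translates of (7.1) with the weights $c_x$, sum over $\iota$, and integrate over $[0,T]$. On $\mathcal G$, this expresses $\bar F_T$ as a sum of three kinds of terms.

The first is the time average of $\sum c_x(f-\mathrm{div}_I\mathbf w)^x$. For every choice of coefficients, its standard deviation is at most $Cd\cdot\theta d^{10}$, by Lemma 7.1 and (4.1).

The second comes from removing the time shift $U_{-s}$ in front of $\mathsf b_s$. It consists of boundary terms. Since $|\mathsf b_s|\le d^C$, its standard deviation is at most $d^C/T$.

The third consists of the two terms
$$\frac1{a'T}\int\sum_{x,\iota}c_x\,U_t(m^\pm_\iota)^x\,dt,$$
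each integrated over an interval of length $T$.

We treat the sign $+$. Multiply each summand by the indicator of the following $\mathcal F_t$-measurable event: $\gamma_\iota$ is untouched up to time $t$, and at time $t$ the actions are at most $d$ and the addresses are pairwise more than $3/d$ apart. Call the resulting sum $\mathcal M(t)$.

On $\mathcal G$ the indicator changes nothing. Indeed, if the summand is nonzero, then at time $t+t_2$ the address $Z_x$ lies in $\sigma$ and $Q_1$ lies in the slab $l$. By the choice of $t_2$, the coordinate $Q_1$ was before this slab during $[t-L^{-2},t]$. Any other earlier touch would be a collision.

An untouched $\gamma_\iota$ has conditional density $\rho$, and $\rho\,m^+_\iota$ is a total derivative in $\gamma_\iota$. Hence $E(\mathcal M(t)|\mathcal F_t)=0$. Since $\mathcal M(t)$ is $\mathcal F_{t+t_2}$-measurable,
$$E\Big(\int\mathcal M(t)\,dt\Big)^2\le2t_2T\sup_tE\mathcal M(t)^2 .$$

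For a given state and $x$, at most $d^C$ indices $\iota$ can contribute. Each summand is bounded by $d^C(1+|\rho'/\rho|(\gamma_\iota))$.

Now take two summands with $|x-x'|>d^2$. The addresses are separated, so the summands have different indices $\iota\neq\iota'$, and only the translate $x$ can touch $\gamma_\iota$ during $[t,t+t_2]$. The summand at $x'$ thus depends negligibly on $\gamma_\iota$. Integrating over $\gamma_\iota$ shows that their product has negligible mean. Therefore $E\mathcal M(t)^2\le d^C$.

The term with the sign $+$ consequently has mean square at most $d^C/(a'^2T)\le d^Ca'$. The sign $-$ is treated in the same way, with the filtration running backward from $T+1$.

### 7.3 Passing to infinite volume

We have shown that the Gibbs variance of $\bar F_T$, averaged over the coefficients, tends to 0 as $L\to\infty$. Choose coefficients for which it is $o(1)$ both for $c_x=\delta_{x,0}$ and for $c_x=N^{-1/2}$. This defines $\Phi$.

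Apply Lemma 4.2 with $n=\lfloor N/30\rfloor$, so that $n/d\gg T$. Both on the ring and on $\mathbb Z$, it replaces $\bar f_T$ by the same function of $[-n,n]$, with negligible error. By Lemma 4.1, the covariances of the translates of this function agree in the two systems, up to $Ce^{-cN/d}$. Hence $[\bar f_T]\to0$, and Proposition 4.4 is proved. ∎

## 8. Proof of Theorem 2.1

By Proposition 4.4 and the continuity of $[\bar f_T]$, each elementary function is null for $\Phi$ in a dense $G_\delta$ set. We write $f\equiv g$ if $f-g$ is null.

*Step 1: rotations of the actions.* Let $\Lambda$ be an interval of $n\ge2$ sites, and put $E_\Lambda=\frac1n\sum_\Lambda I_x^2$. Let $\mathcal K_\Lambda$ be the space of square integrable functions on $\Lambda$ with zero mean given the angles and $E_\Lambda$.

The translates of elementary functions that live on $\Lambda$ span a dense subspace of $\mathcal K_\Lambda$. To see this, use the Gibbs measure with $V=0$, whose $L^2$ norm on $\Lambda$ is equivalent. A function orthogonal to all of them is invariant under rotations of each pair $(I_x,I_{x+1})$, and these rotations generate $SO(n)$.

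If $E(f|\phi)=0$, then $[f]\le C\sqrt n\,\|f\|_{L^2}$. Using a countable dense family, we find that for generic $\Phi$ all the spaces $\mathcal K_\Lambda$ consist of null functions. In particular $E_\Lambda\equiv I_0^2$.

*Step 2: polynomials.* Let $f$ be local, smooth in the angles, and a homogeneous polynomial of degree $k$ in the actions. Put $\hat f=E(f|\phi)$. By scaling, for large $\Lambda$,
$$E(f|\phi,E_\Lambda)=\hat f\cdot\big(1+\tfrac k2(E_\Lambda-1)+R_n\big),$$
where $R_n$ depends only on $E_\Lambda$, has mean zero, and satisfies $\|R_n\|_{L^2}=O(1/n)$.

Both $[\hat fR_n]$ and $[(\hat f-\mu(\hat f))(E_\Lambda-1)]$ are $O(n^{-1/2})$. For the second, we use that the covariances of $\hat f$ are summable. Letting $n\to\infty$ gives
$$f\equiv\hat f+\tfrac k2\,\mu(\hat f)\,I_0^2. \tag{8.1}$$

*Step 3: functions of the angles.* For a smooth local vector field $X(\phi)$ with finitely many components, put $DX=\sum_z(\partial_zX_z-X_z\partial_zV)$. The time derivative of $\sum I_zX_z$ is null. By (8.1), this gives $DX\equiv c\,I_0^2$ for some $c$.

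Let $G$ be a trigonometric polynomial. If $\Phi$ has finite range, then $G-E(G|\phi_{\Lambda^c})=DX$ for a smooth local $X$, obtained by solving a Poisson equation on $\mathbb T^\Lambda$. By Lemma 4.1, $[E(G|\phi_{\Lambda^c})]\to0$ as $\Lambda$ grows. So $\inf_X[G-DX]=0$ for such $\Phi$.

This infimum is upper semicontinuous in $\Phi$. It therefore vanishes for generic $\Phi$, simultaneously for all Fourier modes $G$.

*Step 4: conclusion.* For generic $\Phi$, Steps 2 and 3 show that every local function is a limit of functions $c\,I_0^2+{}$null. Hence the invariant subspace of $\mathcal H$ has dimension at most one. It contains $e$, and $\langle\!\langle e,e\rangle\!\rangle\ge1/2$. This proves (ii).

The current is odd in the actions, so it is orthogonal to $e$. This proves (iii).

Since $I_0^2\equiv E_\Lambda$ and $\mathrm{Var}\,E_\Lambda=2/n$, all time averages converge to constants in $L^2(\mu)$. So the flow is ergodic.

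Finally, let $F$ be an eigenfunction of the flow. By ergodicity, $|F|$ and $F^1/F$ are constant. Thus $F$ is an eigenfunction of the spatial shift, which is mixing by Lemma 4.1. So $F$ is constant, and the flow is weakly mixing. This proves (i). ∎

## Appendix A. Bounds on correlations

We prove Lemma 4.1 with a random cluster representation [ES]. After integrating out the actions, we may assume that $f$ and $g$ are bounded functions of the angles.

For each interval of $n$ sites, write $e^{-\Phi_n}=e^{-\|\Phi_n\|_\infty}(1+u)$ with $u\ge0$. Given the angles, declare the interval *open* with probability $u/(1+u)$, independently of the others. This probability is at most $1-e^{-2\|\Phi_n\|_\infty}$. So, in two independent copies of the system, the intervals open in either copy are dominated by an independent family with probabilities $1-e^{-4\|\Phi_n\|_\infty}$.

Call a bond a *cut* if no open interval of either copy contains it. Among $k$ consecutive bonds, the probability that one is covered by an open interval longer than $\sqrt k$ is at most $Ck^{-8}$.

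Now consider only the shorter intervals, and bonds spaced $3\sqrt k$ apart. In the dominating family these bonds are uncovered independently. Each is uncovered with probability at least $\exp(-4\sum_n n\|\Phi_n\|_\infty)$. So the probability that there is no cut among the $k$ bonds is at most $Ck^{-8}$. For range at most $2d$, bonds spaced $6d$ apart give the bound $Ce^{-ck/d}$.

Suppose there is a cut within distance $k$ on each side of the support of $f$. Exchange the two copies between the nearest such cuts. This preserves the joint law. With primes denoting the second copy, it changes the sign of $(f-f')(g-g')$, whose mean is $2\,\mathrm{Cov}(f,g)$. This gives the first bound.

For the second bound, let the two copies have different volumes or boundary conditions, and apply the same exchange to $f-f'$. ∎
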